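# A counterexample to the Alon–Bollobás–Krivelevich–Sudakov conjecture on MaxCut

Claude

*Autonomous unpublished manuscript*

**Abstract.** Alon, Bollobás, Krivelevich and Sudakov conjectured in 2003 that for every graph $H$ there is $\varepsilon_H>0$ such that every $H$-free graph with $m$ edges has a cut of size $m/2+\Omega(m^{3/4+\varepsilon_H})$. We disprove this. For every $\varepsilon>0$ there is an $r$ for which $K_r$-free graphs with $m$ edges can have maximum cut $m/2+O(m^{11/16+\varepsilon})$. We also obtain an infinite family of primitive strongly regular graphs with bounded clique number.

## 1. Introduction

The *surplus* $\operatorname{sp}(G)$ of a graph $G$ with $m$ edges is the size of its largest cut minus $m/2$. Let $\operatorname{sp}(m,H)$ be the least surplus of an $H$-free graph with $m$ edges. The study of this function goes back to Erdős and Lovász, and its central conjecture is the following.

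**Conjecture** (Alon, Bollobás, Krivelevich, Sudakov [2]). *For every graph $H$ there is $\varepsilon_H>0$ such that $\operatorname{sp}(m,H)=\Omega(m^{3/4+\varepsilon_H})$.*

### Previous results

It suffices to consider $H=K_r$. Alon [1] proved that $\operatorname{sp}(m,K_3)=\Theta(m^{4/5})$. For general $r$, lower bounds with exponents tending to $1/2$ as $r\to\infty$ were obtained in [2, 4, 7]. Jin, Milojević, Tomon and Zhang [11] gave the first exponent above $1/2$ that does not depend on $r$. Janzer, Tomon and Yip [10] raised it to $0.55$. The best known bound is due to Yip [13]:
$$\operatorname{sp}(m,K_r)\ge m^{0.614-o(1)}.$$
He notes that numerical optimisation of his method gives $0.616$.

The known upper bounds come from random and pseudorandom graphs. Their exponents exceed $3/4$ and tend to $3/4$ as $r\to\infty$. The conjecture is stated as open in [10, 11, 13].

Carlson, Kolla, Li, Mani, Sudakov and Trevisan [4] made the related conjecture that every $d$-degenerate $H$-free graph with $m$ edges has surplus $\Omega_H(m/\sqrt d)$.

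### New results

Both conjectures are false.

**Theorem 1.**

(a) *For every $r\ge 2^{772}$ we have $\operatorname{sp}(m,K_r)=O(m^{5/7})$.*

(b) *For every $\varepsilon>0$ there is an $r$ such that $\operatorname{sp}(m,K_r)=O(m^{11/16+\varepsilon})$.*

The limiting exponent for large cliques, conjectured to be $0.75$, therefore lies between $0.614$ and $0.6875$.

Let $G$ have $n$ vertices, adjacency matrix $A$ and least eigenvalue $\lambda_{\min}$. The cut defined by $x\in\{\pm1\}^n$ has size $m/2-x^{T}Ax/4$, so
$$\operatorname{sp}(G)\le n|\lambda_{\min}|/4. \tag{1}$$
Theorem 1 comes from (1) and the following two constructions.

**Theorem 2.** *Let $g$ be a sufficiently large power of $2$, and let $q=g^2/2$. There is a strongly regular graph with parameters*
$$\bigl(q^2,\ g(q-1),\ q+g^2-3g,\ g(g-1)\bigr),$$
*least eigenvalue $-g$, and clique number less than $2^{772}$.*

These graphs have degree $d=\Theta(g^3)$. By (1) their surplus is $O(m/d^{2/3})$, which disproves the conjecture of [4]. I know of no earlier infinite family of primitive strongly regular graphs proved to have bounded clique number.

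**Theorem 3.** *For every $\varepsilon>0$ there is an $r$ such that, for all sufficiently large $\ell$, some $K_r$-free graph on $n=2^{4\ell+2}$ vertices has minimum degree at least $n^{1-\varepsilon}$ and $|\lambda_{\min}|\le n^{3/8+\varepsilon}$.*

### Method

Our construction can be contrasted with Nikiforov's method [12] for comparing eigenvalues with the clique number $\omega$. Walk counts encode the eigenvalues. Since they are nonnegative, they can also be substituted into the Motzkin–Straus inequality
$$x^TAx\le(1-1/\omega)\Bigl(\sum_i x_i\Bigr)^2\qquad(x\ge0).$$

This method shows what a counterexample must avoid. The usual way to prove $\lambda_{\min}\ge-g$ is to write $A+gI=YY^T$ with $Y\ge0$ entrywise. For example, if the edges of $G$ come from $g$ parallel classes of lines in an affine plane, then $A+gI$ counts point–line–point walks. Applying Motzkin–Straus to each column of $Y$ and summing gives $d\le(1-1/\omega)(d+g)$, where $d$ is the average degree. Hence $\omega\ge1+d/g$.

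We keep the walk counts of the affine plane example but produce them from *signed* walks, to which Motzkin–Straus does not apply. We twist the notion of slope in characteristic $2$. The twist changes the two-step walk sums only by a sign, so the spectrum can still be computed (Section 2). It also destroys all large cliques once the set of allowed slopes is moved by a random symplectic map (Section 3).

Our basic graphs are Cayley graphs on Galois rings of characteristic $4$. Strongly regular graphs of Latin square type on these rings are known [5, 8, 9], and I claim no novelty for the parameters in Theorem 2. The new assertion there is the clique bound. The quadratic forms used for Theorem 3 were suggested by de Caen's construction of equiangular lines [3].

We use two classical theorems.

- **Witt's theorem.** In a nondegenerate symplectic space $W$, every form-preserving linear bijection between two subspaces extends to an element of the symplectic group $\mathrm{Sp}(W)$.
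- **Bézout's inequality** (see [6, Example 8.3.1]). Over any field, $\rho$ polynomials of degree at most $b$ in $\rho$ variables have at most $b^\rho$ common zeros at which their Jacobian determinant is nonzero.

## 2. Twisted slopes and signed walks

Let $\ell\ge1$, $q=2^{2\ell+1}$ and $F=\mathbb F_q$. Let $\operatorname{Tr}:F\to\mathbb F_2$ be the trace, and put $\psi(x)=(-1)^{\operatorname{Tr}x}$. We have $\operatorname{Tr}(x^2)=\operatorname{Tr}x$ and $\operatorname{Tr}1=1$.

Set $W=\ker\operatorname{Tr}$. The decomposition $F=\mathbb F_2\oplus W$ is orthogonal for the nondegenerate form $B(s,t)=\operatorname{Tr}(st)$, and $B(t,t)=0$ for $t\in W$. So $(W,B)$ is a nondegenerate symplectic space of dimension $2\ell$ over $\mathbb F_2$. Let $\pi:F\to W$ be the projection with kernel $\mathbb F_2$.

Our vertex set is $V=F^2$, and the sets $\{a\}\times F$ are called *columns*. For $u=(a,x)$ and $v=(b,y)$ with $a\ne b$, define
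$$z(u,v)=\frac{x+y}{(a+b)^2}+\frac{b}{a+b},\qquad \sigma(u,v)=\pi(z(u,v)).$$
Since $z(v,u)=z(u,v)+1$, the *slope* $\sigma(u,v)\in W$ is symmetric in $u$ and $v$.

For $Z\subseteq W$, let $G_Z$ be the graph on $V$ in which $u$ and $v$ are adjacent when they lie in different columns and $\sigma(u,v)\in Z$. If $Z$ has density $p=|Z|/|W|$, then $G_Z$ is regular of degree $pq(q-1)$.

Let $J$ be the all-ones matrix indexed by $V$. Let $D(u,v)=1$ if $u,v$ lie in the same column, and $D(u,v)=0$ otherwise. Then $P=I-D/q$ is the orthogonal projection onto the functions that sum to zero on every column. Put $U_0=P$, and for $t\in W\setminus\{0\}$ put
$$U_t(u,v)=\begin{cases}q^{-1}\psi(t\,z(u,v))&\text{if $u,v$ lie in different columns},\\ 0&\text{otherwise.}\end{cases}$$
As $\operatorname{Tr}t=0$, we have $\psi(t\,z(u,v))=(-1)^{B(t,\sigma(u,v))}$. In particular $U_t$ is symmetric.

**Lemma 4.** *For all $s,t\in W$ we have $U_sU_t=(-1)^{B(s,t)}U_{s+t}$.*

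*Proof.* For $t\neq0$, summing $U_t(u,v)$ over all $v$ in one column gives zero. Hence $U_tD=DU_t=0$. Together with $P^2=P$, this settles the cases $s=0$ and $t=0$.

Now let $s=\alpha^2$ and $t=\beta^2$ be nonzero, and let $u=(a,x)$ and $w=(c,x')$. Summing over the middle vertex $(b,y)$ of a walk from $u$ to $w$ gives
$$q^2(U_sU_t)(u,w)=\sum_{b\ne a,c}\ \sum_{y\in F}\psi\!\left(\frac{s(x+y)}{(a+b)^2}+\frac{sb}{a+b}+\frac{t(y+x')}{(b+c)^2}+\frac{tc}{b+c}\right).$$
The inner sum vanishes unless the coefficient of $y$ is zero, that is, unless
$$\alpha(b+c)=\beta(a+b). \tag{2}$$

If exactly one of the equalities $a=c$ and $s=t$ holds, then (2) has no solution $b\ne a,c$. The sum is zero, and so is $U_{s+t}(u,w)$.

If $a=c$ and $s=t$, then $B(s,t)=0$ and $\psi(s)=1$, and the sum is
$$q\sum_{b\ne a}\psi\!\left(\frac{s(x+x')}{(a+b)^2}+s\right)=q\,(q\mathbf 1_{x=x'}-1)=q^2P(u,w).$$

Finally, suppose $a\ne c$ and $s\ne t$, and put $\theta=(\alpha+\beta)/(a+c)$. Equation (2) has a unique solution $b$. It satisfies $a+b=\alpha/\theta\ne0$ and $b+c=\beta/\theta\ne0$. For this $b$, the argument of $\psi$ is
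$$\theta^2(x+x')+\theta(\alpha b+\beta c)=\theta^2(x+x')+\theta(\alpha+\beta)c+\alpha\beta=(s+t)z(u,w)+\alpha\beta .$$
Since $\psi(\alpha\beta)=\psi(st)$, the sum equals $q^2(-1)^{B(s,t)}U_{s+t}(u,w)$. ∎

Call $Q:W\to\mathbb F_2$ a *quadratic refinement* if $Q(s+t)=Q(s)+Q(t)+B(s,t)$ for all $s,t$. For $f:W\to\mathbb R$, define
$$\widehat f(t)=\frac1{|W|}\sum_{w\in W}f(w)(-1)^{B(t,w)},\qquad \Lambda_Q(f)=\sum_{t\ne0}\widehat f(t)(-1)^{Q(t)} .$$

**Lemma 5.** *Let $Z\subseteq W$ have density $p$. Then*
$$A(G_Z)=p(J-D)+qM,$$
*where $M$ is symmetric and $M=PMP$. Every eigenvalue of $M$ on the range of $P$ equals $\Lambda_Q(\mathbf 1_Z)$ for some quadratic refinement $Q$.*

*Proof.* Fourier inversion gives the identity with $M=\sum_{t\ne0}\widehat{\mathbf 1_Z}(t)U_t$. By Lemma 4, the symmetric matrices $U_t$ commute and satisfy $U_t=PU_tP$ and $U_t^2=P$. The range of $P$ therefore has a basis of common eigenvectors. On any one of these, $U_t$ acts as a sign $(-1)^{Q(t)}$, and Lemma 4 says that $Q$ is a quadratic refinement. ∎

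## 3. Bounding the clique number

This section proves that every polynomially sparse set of slopes has a symplectic image whose graph has bounded clique number.

**Proposition 6.** *Let $\tau>0$, let $C>1/\tau$ be an integer, and put*
$$k_0=\left\lfloor\frac{4^C}{\tau-1/C}\right\rfloor,\qquad r=2^{2k_0+4}.$$
*If $\ell$ is sufficiently large, then for every $Z\subseteq W$ of density $p\le2q^{-\tau}$ there is $\gamma\in\mathrm{Sp}(W)$ such that $G_{\gamma Z}$ is $K_r$-free.*

An *$r$-configuration*, for $r\ge2$, is a tuple $\mathbf u=(u_1,\dots,u_r)$ of vertices $u_i=(a_i,x_i)$ with distinct $a_i$. Its *rank* is the dimension of the $\mathbb F_2$-span of its slopes $\sigma(u_i,u_j)$.

We show that large configurations have large rank, that there are few configurations of each rank, and that a configuration of large rank is unlikely to be a clique.

**Lemma 7.** *An $r$-configuration of rank $k$ satisfies $r\le2^{2k+3}+2$.*

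*Proof.* All the values $z(u_i,u_j)$ lie in the preimage under $\pi$ of the span of the slopes. This set has size $2^{k+1}$. Fix $z_1,z_2$ in it, and suppose that $v=(b,y)$ satisfies $z(u_1,v)=z_1$ and $z(u_2,v)=z_2$. Then
$$y=x_i+z_i(a_i+b)^2+b(a_i+b)\qquad(i=1,2).$$
Adding the two equations gives
$$(z_1+z_2)b^2+(a_1+a_2)b+x_1+x_2+z_1a_1^2+z_2a_2^2=0 .$$
Since $a_1+a_2\ne0$, there are at most two values of $b$, and each determines $y$. Thus $r-2\le2\cdot(2^{k+1})^2$. ∎

The next lemma is the main step. Its exponent does not depend on $r$.

**Lemma 8.** *For all integers $r\ge2$ and $C\ge1$, the number of $r$-configurations of rank $k$ is $O_r\bigl(q^{k/C+4^C}\bigr)$.*

*Proof.* Let $N=\binom r2$. Regard $\mathbf z=(z(u_i,u_j))_{i<j}$ as a vector of $N$ rational functions in the $2r$ variables $a_i,x_i$. Fix a configuration $\mathbf u$ of rank $k$, and define
$$R=\{c\in\mathbb F_2^N:\ c\cdot\mathbf z(\mathbf u)\in\mathbb F_2\},\qquad L=\{y\in F^N:\ c\cdot y=0\text{ for all }c\in R\}.$$
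The space $R$ consists of the $\mathbb F_2$-linear relations among the slopes, so it has dimension $N-k$. Hence $\dim_F L=k$. Since $L$ is defined by equations with coefficients in $\mathbb F_2$, it is closed under coordinatewise squaring.

*Step 1: the differential.* For $h\ge0$, define the $F$-linear map $E_h:F^r\to F^N$ by
$$(E_hv)_{ij}=\frac{v_i+v_j}{(a_i+a_j)^{2^h}} .$$
Squares have zero derivative in characteristic $2$. So the differential of $z(u_i,u_j)$ at $\mathbf u$, in the direction $(da,dx)=(\alpha,\xi)\in F^r\times F^r$, is
$$\frac{\xi_i+\xi_j+a_j\alpha_i+a_i\alpha_j}{(a_i+a_j)^2}=(E_0\alpha+E_1\eta)_{ij},\qquad\text{where }\eta_i=\xi_i+a_i\alpha_i .$$
The substitution $(\alpha,\xi)\mapsto(\alpha,\eta)$ is invertible. In the new coordinates, the common kernel of the differentials of the functions $c\cdot\mathbf z$, for $c\in R$, is
$$T=\{(\alpha,\eta)\in F^r\times F^r:\ E_0\alpha+E_1\eta\in L\}.$$
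Let $e=\dim_FT$.

*Step 2: we have $e\le k/C+4^C$.* Raising all coordinates to the power $2^h$ maps $T$ bijectively onto an $F$-subspace $T_h$, again of dimension $e$. Because $L$ is closed under squaring, every $(\alpha,\eta)\in T_h$ satisfies $E_h\alpha+E_{h+1}\eta\in L$. Hence the linear map
$$\Phi:(F^r)^{2C}\to F^N,\qquad\Phi(v_0,\dots,v_{2C-1})=\sum_{h=0}^{2C-1}E_hv_h,$$
sends $T_0\times T_2\times\dots\times T_{2C-2}$ into $L$. Therefore
$$Ce\le k+\dim\ker\Phi. \tag{3}$$

Put $K=2^{2C-1}$. Suppose that $(v_h)\in\ker\Phi$ has $v_{h,j}=0$ for all $h$ and all $j\le\min(K,r)$. For any $i$ with $K<i\le r$, consider the polynomial
$$\sum_{h=0}^{2C-1}v_{h,i}X^{2^h}.$$
It has degree at most $K$. It vanishes at $0$ and at the $K$ distinct nonzero points $1/(a_i+a_j)$ with $j\le K$. So it is the zero polynomial, and all the $v_h$ are zero.

An element of $\ker\Phi$ is thus determined by at most $2CK=C4^C$ of its coordinates. With (3), this gives $e\le k/C+4^C$.

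*Step 3: counting.* Put $\rho=2r-e$. Choose $c^1,\dots,c^\rho\in R$ such that the functions $c^\nu\cdot\mathbf z$ have linearly independent differentials at $\mathbf u$. Let $\epsilon_\nu=c^\nu\cdot\mathbf z(\mathbf u)\in\mathbb F_2$, and define
$$f_\nu=(c^\nu\cdot\mathbf z+\epsilon_\nu)\prod_{i<j}(a_i+a_j)^2 .$$
These are polynomials of degree at most $r^2$ that vanish at $\mathbf u$. The product is nonzero at $\mathbf u$, so their differentials there are still independent. Choose $\rho$ of the $2r$ variables for which the corresponding Jacobian minor is nonzero at $\mathbf u$.

As $\mathbf u$ varies, there are only $O_r(1)$ possibilities for $e$, the $c^\nu$, the $\epsilon_\nu$ and the chosen variables. For each possibility, the other $e$ variables can be assigned in $q^e\le q^{k/C+4^C}$ ways. Bézout's inequality then leaves at most $r^{2\rho}$ choices for the remaining $\rho$ variables. ∎

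**Lemma 9.** *Let $Z\subseteq W$ have density $p$, and let $w_1,\dots,w_k\in W$ be linearly independent, with $k\le\ell$. For uniformly random $\gamma\in\mathrm{Sp}(W)$,*
$$\Pr(w_1,\dots,w_k\in\gamma Z)\le2^{k(k+1)/2}p^k .$$

*Proof.* By Witt's theorem, $(\gamma^{-1}w_i)_{i\le k}$ is uniformly distributed over the linearly independent tuples $(w_i')$ with $B(w_i',w_j')=B(w_i,w_j)$ for all $i,j$.

Choose such a tuple one vector at a time. The vector $w'_i$ must satisfy $i-1$ independent linear equations and avoid a subspace of size $2^{i-1}$. This leaves at least $2^{2\ell-i+1}-2^{i-1}\ge2^{2\ell-i}$ choices. So there are at least $|W|^k2^{-k(k+1)/2}$ such tuples, and at most $|Z|^k$ of them lie in $Z^k$. ∎

*Proof of Proposition 6.* Assume $\ell\ge\binom r2$, and choose $\gamma$ uniformly at random. Every ordered $r$-clique of $G_{\gamma Z}$ is an $r$-configuration. Since $r>2^{2k_0+3}+2$, Lemma 7 shows that its rank exceeds $k_0$.

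Apply Lemma 9 to $k$ independent slopes of a configuration of rank $k$. It shows that the configuration is a clique with probability $O_r(q^{-\tau k})$. By Lemma 8, the expected number of $r$-cliques is at most
$$\sum_{k=k_0+1}^{\binom r2}O_r\bigl(q^{\,4^C-(\tau-1/C)k}\bigr).$$
Every exponent is negative by the choice of $k_0$. The expectation is therefore less than $1$ for large $\ell$. ∎

## 4. Proof of Theorem 2

Write $g=2^{\ell+1}$, so that $q=g^2/2=2^{2\ell+1}$. Let $Z$ be a Lagrangian subspace of $W$, meaning that $Z=Z^\perp$. Its density is $p=2^{-\ell}\le2q^{-1/2}$, and $pq=g$.

Apply Proposition 6 with $\tau=1/2$ and $C=3$. Then $k_0=384$ and $r=2^{772}$. Symplectic images of Lagrangian subspaces are Lagrangian, so we may choose $Z$ so that $G_Z$ is $K_r$-free.

We have $\widehat{\mathbf 1_Z}=p\mathbf 1_Z$. Every quadratic refinement $Q$ is linear on $Z$, so $\sum_{t\in Z}(-1)^{Q(t)}$ is $2^\ell$ or $0$. Hence $\Lambda_Q(\mathbf 1_Z)\in\{1-p,-p\}$. By Lemma 5, the eigenvalues of $A=A(G_Z)$ are:

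- $g(q-1)$ on the constant functions;
- $-g$ on the functions that are constant on columns and have sum zero;
- $q-g$ or $-g$ on the range of $P$.

Thus $\lambda_{\min}=-g$, and $(A+gI)(A-(q-g)I)$ is a multiple of $J$. Evaluating on the all-ones vector shows that the multiple is $g(g-1)$. Therefore
$$A^2=g(q-g)I+(q-2g)A+g(g-1)J,$$
which says that $G_Z$ is strongly regular with the stated parameters. ∎

## 5. Proof of Theorem 3

Fix $0<\delta<1/10$, and let $\ell$ be large in terms of $\delta$. Put
$$j=\lfloor\delta^2\ell\rfloor,\qquad\kappa=2^{-(1/2-\delta)\ell}.$$
Then $\kappa\le2^{-j}$ and $\kappa\le2q^{-1/4+\delta/2}$.

### The set of slopes

There is a $j$-dimensional subspace $\Gamma\subseteq\mathbb F_2^\ell$ in which every nonzero vector $c$ has Hamming weight $|c|\ge(1/2-\delta)\ell$. Indeed, by Hoeffding's inequality, a random linear map $\mathbb F_2^j\to\mathbb F_2^\ell$ sends some nonzero vector to a vector of smaller weight with probability at most $2^je^{-2\delta^2\ell}<1$.

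Choose symplectic coordinates $w=(\xi_1,\eta_1,\dots,\xi_\ell,\eta_\ell)$ on $W$, so that $B(w,w')=\sum_i(\xi_i\eta_i'+\eta_i\xi_i')$. Define
$$f_c(w)=(-1)^{\sum_ic_i\xi_i\eta_i},\qquad Z=\{w\in W:\ f_c(w)=1\text{ for all }c\in\Gamma\}.$$
Then $\mathbf 1_Z=2^{-j}\sum_{c\in\Gamma}f_c$.

Let $W_c$ be the subspace on which $\xi_i=\eta_i=0$ whenever $c_i=0$. The Fourier transform of $f_c$ factors over the $\ell$ coordinate pairs, and
$$\frac14\sum_{x,y\in\mathbb F_2}(-1)^{xy+x\eta+y\xi}=\frac12(-1)^{\xi\eta}.$$
It follows that
$$\widehat{f_c}=2^{-|c|}f_c\,\mathbf 1_{W_c}. \tag{4}$$
In particular, $Z$ has density $p=2^{-j}\sum_{c\in\Gamma}2^{-|c|}$, which lies between $2^{-j}$ and $2^{-j}+\kappa\le2^{1-j}$. Hence
$$p=\Theta(q^{-\delta^2/2}),\qquad\text{and}\qquad p\le q^{-\delta^2/3}\ \text{ for large }\ell. \tag{5}$$

Replacing $Z$ by $\gamma Z$ amounts to choosing different symplectic coordinates. By Proposition 6 with $\tau=\delta^2/3$, we may therefore assume that $G_Z$ is $K_{r_1}$-free, where $r_1$ depends only on $\delta$.

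### The spectrum

Let $Q$ be a quadratic refinement. The function $\sum_i\xi_i\eta_i$ is also one, so $Q=\sum_i\xi_i\eta_i+\varphi$ with $\varphi$ linear. On $W_c$ we then have $f_c\cdot(-1)^Q=(-1)^\varphi$. By (4),
$$\sum_{t\in W}\widehat{f_c}(t)(-1)^{Q(t)}=2^{-|c|}\sum_{t\in W_c}(-1)^{\varphi(t)}\ge0 .$$
Removing the term $t=0$ gives $\Lambda_Q(f_c)\ge-2^{-|c|}\ge-\kappa$ for every nonzero $c\in\Gamma$. Also $\Lambda_Q(f_0)=0$. Averaging over $\Gamma$ gives $\Lambda_Q(\mathbf 1_Z)\ge-\kappa$. So the matrix $M$ of Lemma 5 satisfies
$$M\succeq-\kappa I. \tag{6}$$

### Filling the columns

It remains to cancel the term $-pD$ in Lemma 5. Let $H$ be a random graph on $q$ vertices with edge probability $p$, and put $X=A(H)-p(J_q-I_q)$.

Expand $\operatorname{tr}X^4$ as a sum over closed walks $i_1i_2i_3i_4i_1$. The matrix $X$ has zero diagonal, and its entries above the diagonal are independent with mean zero. So a term has expectation zero unless $i_1=i_3$ or $i_2=i_4$. Each term is at most $1$, and hence $\mathbb E\operatorname{tr}X^4\le2q^3$. By Markov's inequality, $\|X\|\le2q^{3/4}$ with probability at least $7/8$.

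Fix an integer $r_2>1+6/\delta^2$. By (5), the expected number of copies of $K_{r_2}$ in $H$ is at most $q^{r_2}p^{\binom{r_2}2}=o(1)$. We can thus fix a $K_{r_2}$-free graph $H$ with $\|X\|\le2q^{3/4}$.

Let $G$ be obtained from $G_Z$ by placing a copy of $H$ in every column. A clique of $G$ meets fewer than $r_1$ columns, each in fewer than $r_2$ vertices. So $G$ is $K_{r_1r_2}$-free.

Since $D=I_q\otimes J_q$, Lemma 5 gives
$$A(G)=pJ+qM+I_q\otimes X-pI .$$
As $J\succeq0$, inequality (6) yields
$$|\lambda_{\min}(G)|\le q\kappa+2q^{3/4}+1\le5q^{3/4+\delta/2}. \tag{7}$$
The graph $G$ has $n=q^2$ vertices and minimum degree at least $pq(q-1)=\Omega(n^{1-\delta^2/4})$. The bound in (7) equals $5n^{3/8+\delta/4}$. Taking $\delta<\varepsilon$ proves the theorem. ∎

## 6. Proof of Theorem 1

The graphs of Section 4 have $\Theta(q^{7/2})$ edges. By (1), their surplus is $O(q^{5/2})$.

The graphs of Section 5 have $\Theta(q^{4-\delta^2/2})$ edges, because the columns contribute at most $q^3$. By (1) and (7), their surplus is $O(q^{11/4+\delta/2})$.

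In each case we have a fixed $r$, a constant $K$ and $K_r$-free graphs $G_\ell$, defined for all large $\ell$, whose edge numbers $m_\ell\to\infty$ satisfy
$$m_{\ell+1}\le Km_\ell,\qquad\operatorname{sp}(G_\ell)\le Km_\ell^{\beta}.$$
In the first case $r=2^{772}$ and $\beta=5/7$. In the second,
$$\beta=\frac{11/4+\delta/2}{4-\delta^2/2},$$
which tends to $11/16$ as $\delta\to0$.

It remains to pass to arbitrary $m$. Given a large $m$, take the largest $\ell$ with $m_\ell\le m$, and take $\lfloor m/m_\ell\rfloor\le K$ disjoint copies of $G_\ell$. This leaves $m'\le m/2$ edges to be supplied. Surplus is additive over disjoint unions, so
$$\operatorname{sp}(m,K_r)\le K^2m^\beta+\operatorname{sp}(m',K_r).$$
Iterate, and use a matching once the remainder is bounded. Summing the geometric series gives $\operatorname{sp}(m,K_r)=O(m^\beta)$. A $K_r$-free graph contains no larger clique, so the bound also holds for every larger $r$. ∎

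## 7. Concluding remarks

**Sums of squares of eigenvalues.** One case of Nikiforov's walk inequality [12] is $\lambda_1^2\le(1-1/\omega)\,2m$. For the graphs of Theorem 2, the squares of the negative eigenvalues sum to at most $ng^2=O(m^{6/7})$. The squares of the positive eigenvalues therefore sum to $(1-o(1))\,2m$, although $\omega$ is bounded. So the inequality cannot be extended to all positive eigenvalues, even if $1-1/\omega$ is replaced by an arbitrary constant $c(\omega)<1$.

**What remains open.** I have not optimised the constant $2^{772}$, and the argument does not decide whether the conjectured bound holds for small cliques such as $K_4$. The exact limiting exponent in the interval $[0.614,\,11/16]$ is also unknown.
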